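\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Positive metric entropy near the flat 3-torus]{Positive metric entropy in Riemannian perturbations of the flat 3-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By KAM theory, most geodesics of an almost flat torus are quasi-periodic. D.~Chen showed that a $C^\infty$ small reversible Finsler perturbation of the flat 3-torus can nevertheless have positive metric entropy. We give a short proof of this theorem, in which the perturbation is explicit and Riemannian. Only one coefficient of the metric is changed. Apart from calculus, the proof uses Birkhoff's ergodic theorem and Pesin's entropy formula.
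\end{abstract}

\maketitle

\section{Introduction}
{\renewcommand{\thefootnote}{}\footnotetext{2020 \emph{Mathematics Subject Classification.} 37A35, 37J40, 53D25.

\emph{Key words and phrases.} KAM theory, geodesic flow, flat torus, perturbation, metric entropy.}}

The geodesic flow of a flat torus is the basic example of a nondegenerate integrable system. The theory of Kolmogorov \cite{K}, Arnol'd \cite{A} and Moser \cite{M} shows that after a small perturbation most of its phase space is still filled by invariant tori with quasi-periodic motion. The theory does not describe the remaining orbits, and one would like to know whether they can be chaotic on a set of positive measure, that is, whether the metric entropy can be positive. A horseshoe does not decide this, since it may have measure zero.

Burago and Ivanov \cite{BI} obtained positive metric entropy by a Finsler perturbation of the round sphere $S^n$, $n\geq4$, whose geodesic flow is degenerate. Chen \cite{Ch} then treated the flat 3-torus. He constructed a surface with a Donnay--Burns--Gerber cap \cite{D,BG}, turned its geodesic flow into a perturbed return map, and realized that map by a reversible Finsler metric through the dual lens map theorem of \cite{BI}. Later Burago, Chen and Ivanov \cite{BCI} treated general integrable systems, and Klempnauer \cite{Kl} gave a Finsler example on $\mathbb T^2$. Both papers use the theorem of Berger and Turaev \cite{BT} on Herman's conjecture. The Riemannian case is listed as open in \cite[Remark 2]{BCI}. Liu, Liu, Ures and Zhang \cite{LLUZ} recently settled it for the round 2-sphere, by combining \cite{BT} with the Nash--Moser theorem.

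Each of these proofs first produces a chaotic map and then finds a system which has it as a return map. On $\mathbb T^3=\mathbb T^2\times S^1$, with coordinates $q=(q_1,q_2)$ and $z$, one can instead write the metric down.

\begin{main}
There is a smooth function $U$ on $\mathbb T^2$ such that for all sufficiently small $\epsilon>0$ the geodesic flow of
\begin{equation}\label{metric}
g_\epsilon=dq_1^2+dq_2^2+\frac{dz^2}{1-\epsilon U(q)}
\end{equation}
has positive metric entropy. In particular, every $C^\infty$ neighborhood of the Euclidean metric on $\mathbb T^3$ contains a Riemannian, hence reversible Finsler, metric whose geodesic flow has positive metric entropy.
\end{main}

This contains the main theorem of \cite{Ch}. The same proof works on every flat torus of dimension at least three and bounds the entropy below by a multiple of $\epsilon^{3/2}$, see Remarks \ref{rem1} and \ref{rem2}.

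The proof runs as follows. The vertical momentum of \eqref{metric} is conserved, and an almost vertical geodesic projects to the path of a particle in the potential $-U/2$. The parameter $\epsilon$ is absorbed by the time scale. So we need a single potential, of any size, which is chaotic on an interval of energies. We take a periodic array of radial wells. In Section \ref{well} we show that a well either disperses a beam of orbits or focuses it by a definite amount. In Section \ref{array} we deduce exponential growth when the wells are far apart, and in Section \ref{flat} we return to $\mathbb T^3$.

These ingredients have known sources. Adding a coordinate to turn a potential into a metric goes back to Eisenhart \cite{E}. Chaotic motion among radial potentials was studied by Kubo \cite{Ku}, Knauf \cite{Kn}, and Donnay and Liverani \cite{DL}. The alternative between dispersing and strong focusing, with a circular orbit separating the two cases, is the mechanism of \cite{D,BG,DL}, and Lemma \ref{growth} is an invariant cone argument in the manner of Wojtkowski \cite{W}. What we add is the use of Eisenhart's metric with a small parameter, and a well for which the alternative follows from two explicit integrals on a whole interval of energies. No result of these papers is needed below.

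\section{Preliminaries}
We regard the geodesic flow $\Phi^t$ of a closed Riemannian manifold as the Hamiltonian flow of half the squared norm, restricted to the unit cotangent bundle. It preserves the normalized Liouville measure $\mu$, which has a smooth positive density. The upper Lyapunov exponent of a unit covector $w$ is
$$\chi^+(w):=\limsup_{t\to\infty}\frac1t\ln\|D_w\Phi^t\|\geq0 .$$
We use two classical theorems.

\emph{Pesin's formula} \cite{P}. For a $C^2$ diffeomorphism of a closed manifold preserving a smooth probability measure, the entropy is the integral of the sum of the positive Lyapunov exponents. Hence the metric entropy $h_\mu$ of $\Phi^1$ satisfies
\begin{equation}\label{pesin}
h_\mu\geq\int\chi^+\,d\mu .
\end{equation}

\emph{Birkhoff's theorem.} For a Borel set $A$, the frequency
$$f_A(w):=\lim_{t\to\infty}\frac1t\int_0^t\mathbf 1_A(\Phi^sw)\,ds$$
exists for almost every $w$, and $\int f_A\,d\mu=\mu(A)$.

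For $a,v\in\mathbb R^2$ we write $a\times v:=a_1v_2-a_2v_1$.

\section{Construction of a potential well}\label{well}
Fix a smooth function $\psi:\mathbb R\to[0,\infty)$ such that
\begin{itemize}
\item[(i)] $\psi$ is convex on $[-1,\infty)$ and vanishes on $[0,\infty)$;
\item[(ii)] $\psi\geq5$ on $[-2,-1]$ and $\psi=5$ on $(-\infty,-2]$.
\end{itemize}
To obtain one, take a smooth convex function which vanishes on $[0,\infty)$ and equals $5$ at $-1$, and join it to the constant $5$ by a cutoff on $[-2,-1]$. With $r=|q|$, put
$$U_0(q):=e^{\psi(\ln r)}-1,\qquad M:=\max\sqrt{2+U_0}>12 .$$
The function $U_0$ is smooth and nonnegative on $\mathbb R^2$. It is constant for $r\leq r_1:=e^{-2}$ and vanishes for $r\geq1$. We call $D:=\{r\leq1\}$ the \emph{well} and $\{r\leq\frac1{3M}\}\subset\{r<r_1\}$ its \emph{core}.

The equation $\ddot q=\frac12\nabla U_0(q)$ preserves the energy $E:=|\dot q|^2-U_0(q)$ and the angular momentum $\ell:=q\times\dot q$. We fix $E\in(1,2)$, so that the speed stays between $1$ and $M$. In polar coordinates $(r,\varphi)$,
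\begin{equation}\label{polar}
r^2\dot\varphi=\ell,\qquad r^2\dot r^2=\rho(r)^2-\ell^2,\qquad\text{where }\rho(r):=r\sqrt{E+U_0}.
\end{equation}

\begin{lemma}\label{scatter}
There are a number $b>1/e$ and a smooth function $\Theta$ on $\mathbb R\setminus\{\pm b\}$, both depending on $E$, such that the following holds for solutions of energy $E$.
\begin{itemize}
\item[(a)] A solution coming from infinity with $|\ell|=b$ enters $D$ and never leaves it.
\item[(b)] A solution coming from infinity with $|\ell|\neq b$ returns to infinity, with its velocity turned by the angle $\Theta(\ell)$. Moreover
$$\Theta'(\ell)\leq0\ \text{ for }|\ell|>b,\qquad\Theta'(\ell)\geq4/M\ \text{ for }|\ell|<b.$$
\item[(c)] A solution which meets the core has $|\ell|<b$, goes to infinity in both time directions, and spends time at most $1$ in the core.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma(r):=r\rho'(r)/\rho(r)$ be the derivative of $\ln\rho$ with respect to $s=\ln r$. We have
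$$\ln\rho=s+\tfrac12\ln\bigl(E-1+e^{\psi(s)}\bigr),$$
and $u\mapsto\ln(E-1+e^u)$ is increasing and convex. By (i), $\sigma$ is therefore nondecreasing on $[1/e,\infty)$ and equals $1$ on $[1,\infty)$. By (ii),
\begin{equation}\label{deep}
\rho(r)^2\geq e^{-4}e^5>E=\rho(1)^2\qquad\text{for }r_1\leq r\leq1/e .
\end{equation}
Hence the minimum $b$ of $\rho$ on $[r_1,\infty)$ is attained only in $(1/e,1)$. Let $r_0$ be the largest point where it is attained. Then $b\geq r_0\sqrt E>1/e$ and $\sigma(r_0)=0$. Since $\sigma$ is nondecreasing and $r_0$ is the largest minimum point, $\sigma>0$ on $(r_0,\infty)$. Thus $\rho$ is an increasing diffeomorphism from $(r_0,\infty)$ onto $(b,\infty)$.

If a solution comes from infinity and returns there, its velocity turns by the total change of $\varphi$ minus $\pi$, modulo $2\pi$. By reflection we may take $\Theta$ odd and assume $\ell\geq0$.

\emph{Case $\ell=b$.} By \eqref{polar}, $r$ decreases as long as $r>r_0$, and $|\dot r|=O(r-r_0)$ because $\rho'(r_0)=0$. So $r$ decreases to $r_0$ in infinite time. This proves (a).

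\emph{Case $\ell>b$.} The radius decreases to the point of $(r_0,\infty)$ where $\rho=\ell$. Since $\rho'>0$ there, the solution turns back and leaves symmetrically. On the outgoing half, let $\alpha$ be the angle between the velocity and the radius vector. Then $\rho\sin\alpha=\ell$, so $\alpha$ decreases from $\pi/2$ to $0$ and $\sigma\,dr/r=-\cot\alpha\,d\alpha$. Therefore $d\varphi=\tan\alpha\,dr/r=-d\alpha/\sigma$, and
$$\Theta(\ell)=2\int_0^{\pi/2}\frac{d\alpha}{\sigma\bigl(\rho^{-1}(\ell/\sin\alpha)\bigr)}-\pi .$$
The integrand is smooth, equals $1$ for small $\alpha$, and is nonincreasing in $\ell$. So $\Theta$ is smooth and $\Theta'\leq0$. For $\ell\geq\sqrt E$, when the solution is a straight line, the formula gives $\Theta=0$.

\emph{Case $0\leq\ell<b$.} Now $r^2\dot r^2\geq b^2-\ell^2>0$ for $r\geq r_1$. So the solution moves inward to $r=r_1$, crosses the disc $\{r\leq r_1\}$ along a chord, and moves outward to infinity. Put $\rho_1:=\rho(r_1)$. For $\ell>0$, the angle $\varphi$ changes by $\pi-2\arcsin(\ell/\rho_1)$ along the chord, and by $\arcsin(\ell/\sqrt E)$ along each of the two rays outside $D$. Using \eqref{polar} in between, we get
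$$\Theta(\ell)=2\arcsin\frac{\ell}{\sqrt E}-2\arcsin\frac{\ell}{\rho_1}+2\int_{r_1}^1\frac{\ell}{\sqrt{\rho^2-\ell^2}}\,\frac{dr}{r}.$$
This formula is odd and smooth on $(-b,b)$, and it is also correct for $\ell=0$. The difference of the two arcsines has positive derivative, since $\rho_1>\sqrt E$ by \eqref{deep}. As $\rho\leq M$ on $[r_1,1]$,
$$\Theta'(\ell)\geq2\int_{r_1}^1\frac{\rho^2}{(\rho^2-\ell^2)^{3/2}}\,\frac{dr}r\geq\frac2M\int_{r_1}^1\frac{dr}r=\frac4M .$$
This proves (b).

Finally, a solution which meets the core has $|\ell|\leq\frac1{3M}\cdot M<b$, so it behaves as in the last case. It crosses the core once, along a straight line and with speed at least $1$. This proves (c).
\end{proof}

\section{A periodic array of wells}\label{array}
Put $L:=2M+4$ and place a copy of the well at each point of $L\mathbb Z^2$:
$$U(q):=\sum_{m\in L\mathbb Z^2}U_0(q-m).$$
We study the equation
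\begin{equation}\label{newton}
\ddot q=\tfrac12\nabla U(q),\qquad|\dot q|^2-U(q)=E\in(1,2).
\end{equation}
A \emph{variation} of a solution is a smooth one-parameter family of solutions through it, all with the same $E$. We write $\delta$ for the derivative in the parameter at the given solution.

\begin{lemma}\label{growth}
Suppose that the fraction of $[0,t]$ which a solution of \eqref{newton} spends in the cores tends to $f>0$ as $t\to\infty$. Then the solution has a variation with
$$\limsup_{t\to\infty}\frac1t\ln\bigl(|\delta q(t)|+|\delta\dot q(t)|\bigr)\geq f .$$
\end{lemma}

\begin{proof}
A \emph{visit} is a maximal time interval during which the solution stays in one well. By Lemma \ref{scatter}(c), a visit which meets a core is finite and spends time at most $1$ there. Since $f>0$, there are infinitely many such visits, and so every visit in positive time ends. Shifting time, we may assume that $q(0)$ lies outside the wells.

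Let the $n$th visit begin at time $t_n$, in the well with center $m_n$, and let $\ell_n$ be the angular momentum about $m_n$ during this visit. By Lemma \ref{scatter}(a), $|\ell_n|\neq b$. Let $v_n=\sqrt E(\cos\theta_n,\sin\theta_n)$ be the velocity in the free flight after the $n$th visit, and let $v_0=\dot q(0)$ have direction $\theta_0$. Then for $n\geq1$,
$$\theta_n=\theta_{n-1}+\Theta(\ell_n),\qquad\ell_{n+1}=\ell_n-(m_{n+1}-m_n)\times v_n .$$
The wells are closed and disjoint, so any finite number of these relations persists, with the same centers, for nearby solutions of energy $E$. (A nearby solution may miss a well which $q$ only touches. Then $\Theta(\ell_n)=0$ and the relations still hold.) We differentiate them along a variation. With $x_n:=\delta\ell_n$ and $y_n:=-\delta\theta_n$ we obtain
\begin{equation}\label{linear}
y_n=y_{n-1}-\Theta'(\ell_n)x_n,\qquad x_{n+1}=x_n+\tau_ny_n,
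\end{equation}
where $\tau_n:=(m_{n+1}-m_n)\cdot v_n$. The $n$th flight is a segment in the direction of $v_n$, of length at least $L-2$, whose ends are at distance $1$ from $m_n$ and $m_{n+1}$. Since $|v_n|>1$, it follows that $\tau_n\geq L-4=2M$. It also follows that $t_n\to\infty$.

Choose the variation which moves $q(0)$ perpendicularly to $v_0$ and leaves $\dot q(0)$ fixed. Then $y_0=0$, and we normalize it so that $x_1=1$. We claim that for all $n\geq1$,
$$x_n\neq0\qquad\text{and}\qquad0\leq\frac{y_{n-1}}{x_n}\leq\frac1M .$$
This holds for $n=1$. If it holds for $n$, then \eqref{linear} and Lemma \ref{scatter}(b) give
\begin{equation}\label{ratio}
\frac{x_{n+1}}{x_n}=1+\tau_n\Bigl(\frac{y_{n-1}}{x_n}-\Theta'(\ell_n)\Bigr)\
\begin{cases}
\ \geq1&\text{if }|\ell_n|>b,\\
\ \leq1-2M\cdot\frac3M=-5&\text{if }|\ell_n|<b.
\end{cases}
\end{equation}
In both cases $|x_{n+1}|\geq|x_n|$. Hence
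$$\frac{y_n}{x_{n+1}}=\frac1{\tau_n}\Bigl(1-\frac{x_n}{x_{n+1}}\Bigr)\in\Bigl[0,\frac1M\Bigr],$$
which proves the claim.

By \eqref{ratio}, $|x_n|$ never decreases, and it is multiplied by at least $5>e$ at each visit which meets a core. The number of such visits before $t_n$ is at least the time spent in the cores before $t_n$. Therefore $\ln|x_n|\geq(f+o(1))\,t_n$. On the other hand, differentiating $\ell_n=(q-m_n)\times\dot q$ at the fixed time $t_n$ gives $|x_n|\leq M|\delta q(t_n)|+|\delta\dot q(t_n)|$. The lemma follows.
\end{proof}

\section{Perturbation of the Euclidean metric}\label{flat}
\begin{proof}[Proof of Main Theorem]
A homothety affects neither $C^\infty$ convergence nor positivity of entropy, so we take $\mathbb T^3=\mathbb R^3/L\mathbb Z^3$. Let $U$ be the function of Section \ref{array}. For $0<\epsilon<M^{-2}$, formula \eqref{metric} defines a Riemannian metric, and $g_\epsilon$ tends to the Euclidean metric in $C^\infty$ as $\epsilon\to0$.

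Let $(p,\zeta)$ be the momenta dual to $(q,z)$. The geodesic Hamiltonian is
$$H=\tfrac12\bigl(|p|^2+(1-\epsilon U(q))\,\zeta^2\bigr).$$
Thus $\zeta$ is constant, and on the level $H=\frac12$ we have
$$\dot q=p,\qquad\dot p=\tfrac12\epsilon\zeta^2\,\nabla U(q),\qquad|p|^2-\epsilon\zeta^2U(q)=1-\zeta^2 .$$
Consider the invariant open set of unit covectors
$$\Omega:=\{1+\epsilon<\zeta^{-2}<1+2\epsilon\}.$$
For $w\in\Omega$ put $k:=\sqrt\epsilon\,|\zeta|$. By the equations above, the curve $s\mapsto q(s/k)$ solves \eqref{newton} with $E=(\zeta^{-2}-1)/\epsilon\in(1,2)$. Conversely, every solution with this $E$ comes from a unit covector with the same $\zeta$ and the same initial $z$. So each variation of this curve comes from a tangent vector $\xi$ to the unit cotangent bundle at $w$, and $\delta q(t)$, $\delta p(t)$ are components of $D_w\Phi^t\xi$.

Let $A$ be the set of covectors in $\Omega$ for which $q$ lies in the core. It has nonempty interior, so $\mu(A)>0$. The linear change of time does not alter frequencies and multiplies exponents by $k$. Hence Lemma \ref{growth} gives
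$$\chi^+(w)\geq k\,f_A(w)\geq\sqrt{\frac{\epsilon}{1+2\epsilon}}\,f_A(w)$$
whenever $f_A(w)$ exists and is positive. Where $f_A=0$, in particular outside $\Omega$, the bound holds because $\chi^+\geq0$. By \eqref{pesin} and Birkhoff's theorem,
\begin{equation}\label{bound}
h_\mu\geq\sqrt{\frac{\epsilon}{1+2\epsilon}}\;\mu(A)>0 .
\end{equation}
This completes the proof.
\end{proof}

\begin{remark}\label{rem1}
The proof applies to any flat torus $\mathbb R^n/\Gamma$ with $n\geq3$. Let $z$ range over the span $W$ of $n-2$ vectors of a basis of $\Gamma$, and let $q$ range over the plane $W^\perp$. The projection of $\Gamma$ to $W^\perp$ is a lattice. After a homothety its points are at least $L$ apart, which is all that Section \ref{array} uses. Put the wells at these points, and replace $dz^2$ and $\zeta^2$ by $|dz|^2$ and $|\zeta|^2$.
\end{remark}

\begin{remark}\label{rem2}
In the coordinates $(q,z,\arg p,\zeta)$, the measure $\mu$ is normalized Lebesgue measure on the region $(1-\epsilon U)\zeta^2<1$. The set $A$ is the product of the core, two circles, and two $\zeta$-intervals of length $\epsilon/2+O(\epsilon^2)$. So \eqref{bound} gives $h_\mu\geq c\,\epsilon^{3/2}$ for small $\epsilon$, with $c>0$ independent of $\epsilon$.
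\end{remark}

\end{document}
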